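\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}
\title{Pebbling, Entropy and Time-Space Tradeoffs for\\ Set Equality and Element Distinctness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time $T$ and space $S$ that comparison branching programs need for decision problems on lists of length $n$. Borodin, Fischer, Kirkpatrick, Lynch and Tompa conjectured in 1981 that element distinctness requires $TS=\Omega(n^2)$. The best bound known to us is Yao's $n^2/2^{O(\sqrt{\log n})}$, from 1988. For set equality and set inclusion it is $\Omega(n^{3/2})$, proved by Patt-Shamir and Peleg in 1993.

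Our main result is that set equality and set inclusion require $TS=\Omega(n^2/\log^2(n/S))$, even for randomized programs with two-sided error. Sorting gives $TS=O(n^2)$, so this settles the exponent of the tradeoff. We prove the same bound for element distinctness and set disjointness. This establishes the 1981 conjecture up to a factor $\log^2(n/S)$. Its exact form remains open.

The proof resembles the combination of pebbling and entropy that Komarath and Sarma used for tree evaluation. We place black and white pebbles on the pairs compared in a segment of the computation, and show that a state can keep unusually many pebbles for only a small fraction of the inputs.
\end{abstract}

\section{Introduction}

How much time a computation must spend to make up for a lack of space is a basic question of complexity theory. For sorting the answer is known. Borodin {\em et al.}~\cite{BFKLT} proved $TS=\Omega(n^2)$ for comparison branching programs, Beame~\cite{Beame} proved it for general branching programs, and Pagter and Rauhe~\cite{PR} gave a matching comparison algorithm. These lower bounds measure progress by the number of outputs produced, so they say nothing about decision problems. It was conjectured in~\cite{BFKLT} that the same tradeoff holds for deciding whether the input elements are distinct.

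Borodin, Fich, Meyer auf der Heide, Upfal and Wigderson~\cite{BFMUW} proved $TS=\Omega(n^{3/2}\sqrt{\log n})$ for this problem. They measured progress by the number of comparisons between elements that are adjacent in the sorted order. Yao~\cite{Yao} counted such comparisons recursively in blocks of increasing length and obtained $TS=\Omega(n^{2-\epsilon(n)})$ with $\epsilon(n)=O(1/\sqrt{\log n})$. The restriction to comparisons is essential: randomized algorithms that hash the input values solve the problem in time $\widetilde O(n^{3/2})$ and polylogarithmic space~\cite{BCM,CJWW}.

\medskip
\noindent{\bf Set Equality:} Here the input consists of two lists of $n$ elements, and the question is whether they contain the same values (see Section~\ref{sec:prelim} for formal definitions). Set inclusion asks whether every value of the first list occurs in the second. Patt-Shamir and Peleg~\cite{PP} carried Yao's bound over to set disjointness, but for equality and inclusion they obtained $TS=\Omega(n^{3/2})$. We know of no later improvement of these bounds or of Yao's.

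The two kinds of problem differ in what the program can observe. A program for distinctness must compare all adjacent pairs, but the outcome of a comparison does not announce that the pair is adjacent. A program for equality must find $n$ pairs of equal elements. It is told of each success at once, and may use that knowledge in what follows.

\medskip
\noindent{\bf Our Results:} Space is measured in bits. The two theorems below hold for $\log n\le S\le n/2$, and they allow randomized programs with two-sided error and free access to random bits.

\begin{theorem}[Main Theorem]\label{thm:main}
A comparison branching program that solves set equality or set inclusion in time $T$ and space $S$ satisfies $TS=\Omega(n^2/\log^2(n/S))$.
\end{theorem}

The same hard inputs give the following improvement of Yao's bound.

\begin{theorem}\label{thm:ed}
A comparison branching program that solves element distinctness or set disjointness in time $T$ and space $S$ satisfies $TS=\Omega(n^2/\log^2(n/S))$.
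\end{theorem}

Thus the time-space product of all four problems is $n^2$ up to a polylogarithmic factor. We fall short of the exact conjecture of~\cite{BFKLT} by the factor $\log^2(n/S)$, which is $(\log\log n)^2$ when $S=n/\log n$. Table~\ref{tab} collects the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
Problem & Earlier lower bound & This paper & Upper bound\\ \hline
Equality, inclusion & $n^{3/2}$ \cite{PP} & $n^2/\log^2(n/S)$ & $n^2$ \cite{PR}\\
Disjointness & $n^2/2^{O(\sqrt{\log n})}$ \cite{PP} & $n^2/\log^2(n/S)$ & $n^2$ \cite{PR}\\
Distinctness & $n^2/2^{O(\sqrt{\log n})}$ \cite{Yao} & $n^2/\log^2(n/S)$ & $n^2$ \cite{PR}
\end{tabular}
\caption{Bounds on $TS$, up to constant factors, for $\log n\le S\le n/\log n$.}\label{tab}
\end{table}

Our technique resembles that of Komarath and Sarma~\cite{KS}, who built on the entropy method of Jukna and \v{Z}\'ak~\cite{JZ}. They attach black and white pebbles to the states of a branching program and show that a state with many pebbles serves few inputs. Our pebbles lie on pairs of input positions, and they obey different rules. A black pebble marks a pair that was compared and found equal. A white pebble marks a pair that was compared, found unequal, and is adjacent among the elements read so far. It is removed when a later element falls in between.

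The counting of adjacent comparisons comes from~\cite{BFKLT,BFMUW}, and the recursion over block lengths comes from~\cite{Yao}. We add two estimates. First, when the number of elements read doubles, the fraction of white pebbles that survive is essentially at most one half. This cancels the doubling of the block length, so no constant factor is lost at a level of the recursion. Second, black pebbles cannot be obtained without many more white ones. This lets the recursion tolerate a program that recognizes its successes.

Section~\ref{sec:prelim} defines the model, the hard inputs and the pebbles. Sections~\ref{sec:eq} and~\ref{sec:ed} prove Theorems~\ref{thm:main} and~\ref{thm:ed}. Section~\ref{sec:more} treats lists of different lengths and tests other than comparisons.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base 2, and $[n]=\{1,\dots,n\}$. We assume $n\ge200$ and $\log n\le S\le n/2$, and we write $\Lambda=\log(n/S)\ge1$. The input positions are divided into two lists, $A=\{1,\dots,n\}$ and $B=\{n+1,\dots,2n\}$.

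\begin{definition}[The Problems]
The input is a sequence $x_1,\dots,x_{2n}$ of rational numbers. Let $X_A=\{x_i:i\in A\}$ and $X_B=\{x_i:i\in B\}$. \emph{Set equality} asks whether $X_A=X_B$. \emph{Set inclusion} asks whether $X_A\subseteq X_B$. \emph{Set disjointness} asks whether $X_A\cap X_B=\emptyset$. \emph{Element distinctness} asks whether all $2n$ numbers are different.
\end{definition}

\begin{definition}[Comparison Branching Program \cite{BFKLT}]
A deterministic program is a directed acyclic graph of \emph{states} with a designated start state. A final state is labelled with an answer. Every other state is labelled $i:j$ for two different positions, and has three outgoing edges, followed when $x_i<x_j$, $x_i=x_j$ and $x_i>x_j$ respectively. The program has \emph{space} $S$ if it has at most $2^S$ states.

A randomized program of space $S$ is a probability distribution over deterministic programs of space $S$. It \emph{solves} a problem if it is correct with probability at least $2/3$ on every input. It has \emph{time} $T$ if the expected number of comparisons is at most $T$ on every input.
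\end{definition}

All our lower bounds use one set of inputs.

\begin{definition}[Hard Inputs]
Let $E$ be the set of inputs in which each of the two lists is a permutation of $[n]$. For $x\in E$, the two positions that hold the same value form a \emph{twin pair}. We write $i\prec j$ if $x_i<x_j$, or if $x_i=x_j$ with $i\in A$ and $j\in B$.
\end{definition}

The relation $\prec$ is a total order on the positions, and the members of a twin pair are consecutive in it. For a set $U$ of positions, we call two members of $U$ \emph{adjacent in $U$} if no member of $U$ lies between them in $\prec$.

\begin{proposition}\label{prop:twins}
Suppose a randomized program solves set equality or set inclusion. For every $x\in E$, each twin pair is compared on $x$ with probability at least $1/3$.
\end{proposition}
\begin{proof}
Raise the value of the $B$-member of the pair by $1/2$. This turns a ``yes'' instance into a ``no'' instance, so the acceptance probability drops by at least $1/3$. The only comparison whose outcome changes is the one between the two twins. A deterministic program that does not make this comparison on $x$ gives the same answer on both inputs.
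\end{proof}

\subsection{Pebbling}

We place pebbles with the help of an auxiliary procedure that has unlimited memory.

\begin{definition}[Reader]
A \emph{reader} is a deterministic adaptive procedure that makes finitely many moves of two kinds on an input $x\in E$.
\begin{enumerate}
\item It \emph{reads} a new position, and learns its place in $\prec$ among the positions already read.
\item It \emph{tests} two positions already read, and learns whether their values are equal.
\end{enumerate}
Its \emph{history} is the sequence of its moves and their outcomes. A tested pair with equal values carries a \emph{black pebble}. A tested pair with unequal values carries a \emph{white pebble} as long as it is adjacent in the set of positions read.
\end{definition}

The history determines the pebbles. A black pebble is never removed. A read places no pebble and removes at most one white pebble. A test places a pebble exactly when the pair is adjacent and has not been tested before. A reader finds the outcome of a comparison $i:j$ by reading both positions, if necessary, and testing them.

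\subsection{Entropy Method}

We use the method of~\cite{JZ} in the following form. Assign each input in a set $G\subseteq E$ a label made of a few states of the program and a small amount of other data. Suppose there are $N$ labels, and each receives at most a fraction $\eta$ of $E$. That is, each class has entropy at least $\log(1/\eta)$ below that of $E$. Then $|G|\le N\eta|E|$. For us $G$ is the set of inputs with too many pebbles, and a label consists of two states and a level of the recursion.

Probabilities concerning readers always refer to a uniformly random $x\in E$. We never condition on the event that the computation reaches a given state. The count of labels accounts for everything that a state may know about $x$.

\section{Nearly Tight Bounds for Set Equality}\label{sec:eq}

We first record the upper bound.

\begin{theorem}\label{thm:upper}
For $\log n\le S\le n/\log n$, each of the four problems has a deterministic program of space $O(S)$ and time $O(n^2/S)$.
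\end{theorem}
\begin{proof}
In this range, Pagter and Rauhe~\cite{PR} list the positions of a read-only input in sorted order, using comparisons, $O(S)$ bits of memory and $O(n^2/S)$ time. Run their algorithm on all $2n$ positions, breaking ties by position. Compare each listed element with the previous one, and remember which lists have contributed to the current run of equal values. This decides each problem with $O(\log n)$ further bits. A step counter of $O(\log n)$ bits makes the program acyclic.
\end{proof}

For the lower bound, fix a deterministic program of space $S$ and an input $x\in E$. The \emph{block} $(v,k)$ consists of the $2^k$ steps that the program makes on $x$ when started at the state $v$. It is defined whether or not the computation on $x$ visits $v$. A program that has reached a final state stays there and makes no comparisons.

Put $m_k=2^{k+1}$, and let $h$ be the largest integer with $m_h\le n/100$. Then $2^h>n/400$. We attach to each block with $k\le h$ a set of exactly $m_k$ positions that contains all positions compared in the block.

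\begin{definition}[Pebbling Configuration at a State]\label{def:conf}
Let $K(v,0)$ be the pair compared at $v$, or $\{1,2\}$ if $v$ is final. For states $u,v$ and $k<h$, let $K(u,v,k)$ be the union $K(u,k)\cup K(v,k)$, padded to size $2m_k$ with the smallest unused positions. If $v'$ is the state at which the block $(v,k)$ ends, put
\[
K(v,k+1)=K(v,v',k).
\]
A pair compared in the block $(v,k)$ is \emph{pebbled} if it is adjacent in $K(v,k)$. Its pebble is black if it is a twin pair, and white otherwise. Let $b(v,k)$ and $w(v,k)$ be the numbers of black and white pebbles.
\end{definition}

Every twin pair compared in a block is pebbled, and $K(u,v,k)=K(v,u,k)$. A reader can \emph{explore} a block by following the recursion of Definition~\ref{def:conf}. In doing so it reads exactly those positions of $K(v,k)$ that it has not yet read, and it tests exactly the pairs compared in the block.

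The next two claims describe a single move of a reader.

\begin{claim}\label{cl:read}
Fix a history in which $r\le n/4$ positions have been read, and suppose the next move is a read. Given this history, each white pebble is removed by the move with probability at least $\frac{1-r/n}{r+1}$ and at most $\frac{3}{r+2}$.
\end{claim}
\begin{proof}
Condition further on all order and equality relations among the $r$ values read. These relations determine the history. Suppose there are $d$ different values, and that $a$ of the positions read belong to the same list as the new position. Then $a\le d$ and $r/2\le d\le r$.

Every choice of the set of $d$ values extends to equally many inputs, so this set is a uniform $d$-subset of $[n]$. The new value is uniform among the $n-a$ values not yet seen in its own list. It differs from all $d$ values with probability $(n-d)/(n-a)$. In that case the $d+1$ values form a uniform subset with a uniformly chosen new member, so the new value is equally likely to lie in each of the $d+1$ gaps.

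Let the white pebble lie on $i\prec j$. Then $x_i<x_j$ are consecutive among the $d$ values. The new value lies strictly between them with probability
\[
\frac{n-d}{n-a}\cdot\frac1{d+1},
\]
which is at least $(1-r/n)/(r+1)$ and at most $2/(r+2)$. There is only one other way to remove the pebble. If the new position is in $A$ its value must be $x_j$, and if it is in $B$ its value must be $x_i$. This has probability at most $1/(n-r)\le1/(r+2)$.
\end{proof}

\begin{claim}\label{cl:test}
Fix a history in which $r\le n/2$ positions have been read, and suppose the next move tests an adjacent pair not tested before. The conditional probability $\pi$ that the pair is equal satisfies $\pi\le(1-\pi)\cdot 2r/n$.
\end{claim}
\begin{proof}
The inputs with this history are those with a given order $\prec$ on the positions read and given outcomes of the earlier tests. Only an adjacent pair $i\prec j$ with $i\in A$ and $j\in B$ can be equal. Call such pairs candidates, and note that they are pairwise disjoint. If the pair to be tested is not a candidate, then $\pi=0$.

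Classify the inputs by the set $\Theta$ of candidates that are equal. The possible sets are exactly those that agree with the earlier tests. If $a$ of the positions read lie in $A$, the class of $\Theta$ contains
\[
\binom{n}{r-|\Theta|}\,(n-a)!\,(n-r+a)!
\]
inputs. Deleting the pair to be tested is an injection from the possible sets that contain it to those that do not. With $d=r-|\Theta|\le r-1$, the ratio of the sizes of the two classes is
\[
\binom nd\Big/\binom n{d+1}=\frac{d+1}{n-d}\le\frac{2r}{n}.
\]
Summing over $\Theta$ proves the claim.
\end{proof}

We now combine many moves. The first lemma shows that doubling the number of positions read halves the white pebbles.

\begin{lemma}\label{lem:white}
Let $m\le n/100$ and $\lambda>0$. Fix a history with exactly $m$ positions read and $w$ white pebbles. Suppose the reader continues until exactly $2m$ positions are read, and let $w'$ of these $w$ pebbles remain. With conditional probability at least $1-e^{-\lambda}$,
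\[
w'\le\Big(\frac12+\frac mn\Big)w+\sqrt{\lambda w/2}.
\]
\end{lemma}
\begin{proof}
Put $\alpha_r=(1-r/n)/(r+1)$. Suppose that $r$ positions have been read and $q$ of the $w$ pebbles remain. A test does not change $q$. By Claim~\ref{cl:read}, a read changes $q$ to $q'\in\{q-1,q\}$, and $q'=q-1$ with probability at least $q\alpha_r$. For $y\ge0$, Bernoulli's inequality gives
\[
\Ex\,(1+y)^{q'}\le(1+y)^q\Big(1-\frac{q\alpha_ry}{1+y}\Big)\le\big(1+(1-\alpha_r)y\big)^q .
\]
Apply this for $r=2m-1,\dots,m$ in turn. Since $1-\alpha_r=\frac r{r+1}(1+\frac1n)$, we obtain $\Ex\,(1+y)^{w'}\le(1+py)^w$, where
\[
p=\prod_{r=m}^{2m-1}(1-\alpha_r)=\frac12\Big(1+\frac1n\Big)^m\le\frac12+\frac mn .
\]
Take $y=e^\theta-1$ with $\theta\ge0$. Hoeffding's inequality $1-p+pe^\theta\le e^{\theta p+\theta^2/8}$~\cite{Hoeffding} gives $\Ex\,e^{\theta(w'-pw)}\le e^{\theta^2w/8}$. For $w>0$, Markov's inequality with $\theta=\sqrt{8\lambda/w}$ proves the lemma. The case $w=0$ is trivial.
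\end{proof}

The second lemma bounds the black pebbles in terms of the white ones that remain at the end.

\begin{lemma}\label{lem:black}
Let $2\le m\le n/100$ and $\lambda>0$. Suppose a reader begins by reading $m$ positions without any test, and reads at most $2m$ positions in all. Let it finish with $b$ black and $w$ white pebbles. With probability at least $1-e^{-\lambda}$,
\[
b\le\frac{40m}{n}\,w+2\lambda .
\]
\end{lemma}
\begin{proof}
For $m\le r\le2m$ define
\[
\delta_r=\frac{2m}{n}\cdot\frac{r^3-r}{m^3-m}.
\]
Then $2r/n\le\delta_r\le20m/n\le1/5$, and $\big(1-\frac3{r+2}\big)\delta_{r+1}=\delta_r$ for $r<2m$. When $r$ positions have been read and there are $b$ black and $w$ white pebbles, put
\[
Z=2^b(1-\delta_r)^w .
\]
After the first $m$ reads, $Z=1$. We show that no later move increases $Z$ in conditional expectation.

\emph{Tests.} Only the first test of an adjacent pair changes $Z$. By Claim~\ref{cl:test}, it multiplies $Z$ in expectation by
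\[
2\pi+(1-\pi)(1-\delta_r)=1+\pi-(1-\pi)\delta_r\le1 .
\]

\emph{Reads.} Put $\beta=3/(r+2)$ and $\delta=\delta_{r+1}$. By Claim~\ref{cl:read}, a white pebble is removed with probability at most $w\beta$. So the expected new value of $Z$ is at most
\[
2^b(1-\delta)^w\Big(1+\frac{w\beta\delta}{1-\delta}\Big)\le2^b(1-\delta+\beta\delta)^w=2^b(1-\delta_r)^w .
\]

Hence the final value of $Z$ has expectation at most 1, and it is at most $e^\lambda$ with probability at least $1-e^{-\lambda}$. Since $1-\delta\ge2^{-2\delta}$ for $0\le\delta\le1/2$, this final value is at least $2^{\,b-40mw/n}$. Taking logarithms proves the lemma.
\end{proof}

We can now prove the key lemma. It says that on almost every input, no state starts a long block that finds many twin pairs.

\begin{lemma}\label{lem:key}
For all but a fraction $1/n$ of the inputs $x\in E$, every state $v$ satisfies
\[
b(v,h)+w(v,h)\le48\,S\Lambda^2 .
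\]
\end{lemma}
\begin{proof}
Put $\lambda=4S$. For states $u,v$ and $k<h$, let $w(v,k\mid u)$ be the number of white pairs of the block $(v,k)$ that are adjacent in $K(u,v,k)$. Consider the inequalities
\begin{align}
b(v,k)&\le\frac{40m_k}{n}\,w(v,k)+2\lambda,\label{eq:b}\\
w(v,k\mid u)&\le\Big(\frac12+\frac{m_k}{n}\Big)w(v,k)+\sqrt{\lambda\,w(v,k)/2}.\label{eq:w}
\end{align}
We first show that for fixed $u,v,k$, each of them fails on at most a fraction $e^{-\lambda}$ of $E$.

For~\eqref{eq:b}, let a reader read the positions $1,\dots,m_k$ and then explore $(v,k)$. It reads at most $2m_k$ positions and finishes with $b(v,k)$ black pebbles. It has at most $w(v,k)$ white pebbles, because each of them lies on a pair that is adjacent in a superset of $K(v,k)$. Lemma~\ref{lem:black} applies.

For~\eqref{eq:w}, let a reader first explore $(v,k)$. It has then read exactly $m_k$ positions and has $w(v,k)$ white pebbles. Next let it explore $(u,k)$ and read the rest of $K(u,v,k)$. It has now read exactly $2m_k$ positions, and $w(v,k\mid u)$ of those pebbles remain. Lemma~\ref{lem:white} applies.

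Now use the entropy method. If an input violates~\eqref{eq:b} or~\eqref{eq:w} for some triple $(u,v,k)$, label it with one such triple. There are at most $n2^{2S}\le2^{3S}$ labels, and each receives at most a fraction $2e^{-4S}\le2^{1-5S}$ of $E$. The labelled inputs therefore form a fraction at most $2^{1-2S}\le1/n$.

Fix an unlabelled input, and put $M_k=\max_v\,(b(v,k)+w(v,k))$. A block $(v,k+1)$ consists of two halves, $(v,k)$ and $(v',k)$. Each of its pebbled pairs was compared in one of the halves. Such a pair is adjacent in $K(v,v',k)$, so it is also pebbled in that half. Hence
\[
b(v,k+1)+w(v,k+1)\le b(v,k)+w(v,k\mid v')+b(v',k)+w(v',k\mid v).
\]
The state $v'$ depends on the input, but~\eqref{eq:b} and~\eqref{eq:w} hold on this input for all pairs of states. They give
\begin{align*}
M_{k+1}&\le\Big(1+\frac{82m_k}{n}\Big)M_k+\sqrt{2\lambda M_k}+4\lambda\\
&\le\Big(1+\frac{82m_k}{n}\Big)\big(\sqrt{M_k}+2\sqrt\lambda\big)^2 .
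\end{align*}
Since $\sum_{k<h}m_k\le n/100$, the product of the factors $1+82m_k/n$ is at most $e^{0.82}<3$.

We always have $M_k\le2^k$. Put $j=\lfloor\log\lambda\rfloor$. If $j\ge h$, then $M_h\le\lambda$ and we are done. Otherwise $M_j\le\lambda$ and $h-j\le\log(n/(400S))\le\Lambda-1$. Iterating the recurrence from level $j$, we get
\[
\sqrt{M_h}\le\sqrt3\,\big(1+2(h-j)\big)\sqrt\lambda\le2\Lambda\sqrt{3\lambda}.
\]
Thus $M_h\le12\lambda\Lambda^2=48S\Lambda^2$.
\end{proof}

The resulting tradeoff applies to any program that finds twin pairs, whatever answer it gives.

\begin{lemma}\label{lem:trade}
Suppose a randomized program of time $T$ and space $S$ compares, on a uniformly random $x\in E$, at least $n/3$ different twin pairs in expectation. Then $TS\ge n^2/(60000\,\Lambda^2)$.
\end{lemma}
\begin{proof}
Fix a deterministic program in the support. A computation with $t$ comparisons is covered by at most $1+400t/n$ blocks of level $h$. On the inputs covered by Lemma~\ref{lem:key}, each block compares at most $48S\Lambda^2$ different twin pairs. The other inputs contribute at most 1 to the expectation, since there are only $n$ twin pairs. Averaging over inputs and programs gives
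\[
\frac n3\le1+48S\Lambda^2\Big(1+\frac{400T}{n}\Big).
\]
The hypothesis also implies $T\ge n/3$, that is, $1\le3T/n$. So the right side is at most $20000\,TS\Lambda^2/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:twins}, the program satisfies the hypothesis of Lemma~\ref{lem:trade}.
\end{proof}

\begin{remark}
The proof uses only inputs in which neither list has a repeated value. The bound therefore holds under that promise, and it also holds for equality of multisets.
\end{remark}

\section{Nearly Tight Bounds for Element Distinctness}\label{sec:ed}

The upper bound is part of Theorem~\ref{thm:upper}. For the lower bound we move the twins slightly apart. For $x\in E$, let $x^+$ be the input obtained by adding $1/2$ to every value in the list $B$. Its values are all different, and their order is $\prec$.

\begin{proposition}\label{prop:plus}
Suppose a randomized program solves element distinctness or set disjointness. For every $x\in E$, each twin pair of $x$ is compared on $x^+$ with probability at least $1/3$.
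\end{proposition}
\begin{proof}
The input $x^+$ is a ``yes'' instance of both problems. Restoring the original value of the $B$-member of the pair gives a ``no'' instance. This changes the outcome of no comparison other than the one between the twins. The conclusion follows as in Proposition~\ref{prop:twins}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
Modify each deterministic program in the support as follows. At a state $i:j$ with $i\in A$ and $j\in B$, redirect the edge for $=$ to the target of the edge for $<$. At a state $i:j$ with $i\in B$ and $j\in A$, redirect it to the target of the edge for $>$.

The modified program has the same states. On $x\in E$ it follows the path that the original program follows on $x^+$. The same correspondence holds for every input, with $1/2$ replaced by a small enough positive number, so the time is still at most $T$. By Proposition~\ref{prop:plus}, the modified program satisfies the hypothesis of Lemma~\ref{lem:trade}.
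\end{proof}

For element distinctness on an odd number of inputs, fix one input to be larger than all the others and bypass the states that compare it.

\section{Further Lower Bounds Using the Entropy Method}\label{sec:more}

Lemma~\ref{lem:trade} also applies to lists of different lengths.

\begin{theorem}
Let $n'\le n$ and $\log n\le S\le n/4$. Suppose a randomized program of time $T$ and space $S$ decides whether a list of length $n'$ is included in a list of length $n$, or decides whether two such lists are disjoint. Then $TS=\Omega(n'n/\log^2(n/S))$.
\end{theorem}
\begin{proof}
Cover $A$ by $\lceil n/n'\rceil$ sets of size $n'$. Run the program on each of these sets in turn, with $B$ as the long list, and ignore its answers. For disjointness, first redirect the edges as in the proof of Theorem~\ref{thm:ed}. The combined program has time at most $2nT/n'$ and at most $n2^S\le2^{2S}$ states.

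Each twin pair has its $A$-member in one of the sets. The argument of Proposition~\ref{prop:twins} or~\ref{prop:plus} shows that the corresponding run compares the pair with probability at least $1/3$. Now apply Lemma~\ref{lem:trade} with space $2S$.
\end{proof}

Over an unbounded domain, other tests of bounded arity are no stronger than comparisons. This is the Ramsey argument of Moran, Snir and Manber~\cite{MSM}. Call a program \emph{$c$-local} if each non-final state branches on an arbitrary function that depends on at most $c$ input values and has at most $c$ outcomes.

\begin{theorem}
Fix $c$, and let $\log n\le S\le n/4$. A deterministic $c$-local program that solves one of the four problems on all inputs from $\mathbb N$, in time $T$ and space $S$, satisfies $TS=\Omega(n^2/\log^2(n/S))$.
\end{theorem}
\begin{proof}
Colour each set $\{z_1<\dots<z_c\}\subset\mathbb N$ by the outcomes of all tests of the program under all substitutions of $z_1,\dots,z_c$ for their arguments. There are finitely many colours, so Ramsey's theorem gives an infinite homogeneous set $D$. Any at most $c$ members of $D$ extend by larger members to a $c$-subset of $D$. Hence, on inputs from $D$, the outcome of each test depends only on the order and equality relations among its arguments.

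Replace each state by a comparison tree of constant size that determines these relations. This gives a comparison program of time $O(T)$ and space $S+O(1)$ that is correct on inputs from $D$. Every input has the same order and equality relations as some input from $D$, so the program is correct on all inputs. Theorems~\ref{thm:main} and~\ref{thm:ed} apply.
\end{proof}

\section{Conclusion}

Set equality and set inclusion have time-space product $n^2$ on comparison branching programs, up to a factor $\log^2(n/S)$, and randomization does not change this. The same holds for element distinctness and set disjointness. All four bounds follow from one statement about the pebbles that a block of $\Theta(n)$ comparisons can hold.

The main open problem is to remove the remaining factor, and so prove the conjecture of~\cite{BFKLT} exactly. The loss occurs in the recurrence of Lemma~\ref{lem:key}. At each of $\log(n/S)$ levels, we allow a state to spend all of its $S$ bits on keeping white pebbles alive, and this adds $O(\sqrt S)$ to the square root of their number. A sharper proof might show that the levels must share these bits.

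\end{document}
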